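\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[]{Weak Density of Solutions to the Subcritical Special Lagrangian Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$, we prove that real-analytic solutions of the special Lagrangian equation on the unit ball of $\R^n$ are dense in the space of distributions if and only if the phase is subcritical. In fact, at a subcritical phase every continuous function is uniformly close to the weak limit of a uniformly bounded sequence of solutions. We also show that, up to a fixed quadratic form, any $L^p$ function of $n-2$ variables ($n-3$ variables at finitely many phases) is a strong $L^p$ limit of solutions.
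\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Harvey and Lawson \cite{HL82} showed that the gradient graph $\{(x,Du(x))\}\subset\C^n$ of a $C^2$ function $u$ minimizes volume whenever $u$ solves the special Lagrangian equation
\begin{equation}\label{eq:SL}
F(D^2u):=\sum_{j=1}^n\arctan\lambda_j(D^2u)=\Theta
\end{equation}
for a constant phase $\Theta$. Here $\lambda_j(D^2u)$ denote the eigenvalues of the Hessian. The equation is elliptic for every $\Theta$, but its level set is convex only for $|\Theta|\ge(n-2)\pi/2$, see Yuan \cite{Yuan06}. These phases are called \textit{critical} (equality) and \textit{supercritical}. The phases $|\Theta|<(n-2)\pi/2$ are \textit{subcritical}.

Write $x=(q,z)\in\R^{n-1}\times\R$. Let $B_r$ and $B_r'$ be the balls of radius $r$ about the origin in $\R^n$ and $\R^{n-1}$, and set
$$
Z=\overline{B_1'}\times[-1,1]\supset B_1 .
$$
By a \textit{solution on} a compact set we mean a real-analytic solution of \eqref{eq:SL} in a neighborhood of that set.

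Our main theorem says that a subcritical equation puts no constraint on the weak limits of its solutions.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $|\Theta|<(n-2)\pi/2$. For every $f\in C(Z)$ and every $\eta>0$, there are $\tilde f\in C(Z)$ with $\|\tilde f-f\|_{L^\infty(Z)}<\eta$ and solutions $u_k$ on $Z$ such that
\[
\sup_{k\ge1}\|u_k\|_{L^\infty(Z)}<\infty
\qquad\text{and}\qquad
u_k\overset{*}{\rightharpoonup}\tilde f\quad\text{in }L^\infty(Z).
\]
Moreover, $f$ itself is the limit in $\mathcal D'(B_1)$ of a sequence of solutions on $Z$. Hence solutions are dense in $\mathcal D'(B_1)$. They are not dense when the phase is critical or supercritical.
\end{theorem}

In all but two or three of the variables, the approximation can be made strong.

\begin{theorem}\label{thm:strong}
Let $n\ge3$ and $|\Theta|<(n-2)\pi/2$. Set $d=3$ if $\Theta\in n\pi/2+\pi\Z$, and $d=2$ otherwise. There is a constant $\mu=\mu(n,\Theta)$ such that, for every $1\le p<\infty$ and every $g\in L^p(\R^{n-d})$, the function
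\[
\frac{\mu}{2}\,(x_1^2+\dots+x_d^2)+g(x_{d+1},\dots,x_n)
\]
is the limit in $L^p(B_1)$ of a sequence of solutions on $\overline{B_1}$.
\end{theorem}

At critical and supercritical phases the equation is rigid. The gradient estimate of Warren--Yuan \cite{WY10} and the Hessian estimate of Wang--Yuan \cite{WY14} imply that every bounded sequence of solutions has a subsequence converging smoothly, in the interior, to a solution.

At subcritical phases, the first negative results concerned the regularity of a single solution. Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} and Wang--Yuan \cite{WY13} found $C^{1,\alpha}$ viscosity solutions that are not $C^2$. Mooney--Savin \cite{MS24} and Mooney--Shankar \cite{MS25} found Lipschitz ones that are not $C^1$. Bhattacharya--Orriols--Skorobogatova \cite{BOS} found a singular $C^{1,1}$ solution in dimension five. The work closest to ours is that of Fan--Li--Wang \cite{FLW}. They showed that a family of helicoidal entire solutions, which belongs to Joyce's examples \cite{Joyce}, is bounded on $B_1$ but not equicontinuous. Li--Wei \cite{LW} then proved that, in dimension three, a gradient estimate does hold when $\osc_{B_1}u\le M<\sec\Theta$, and that this threshold is sharp.

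The family in \cite{FLW} converges weakly to one particular quadratic polynomial. This leaves open whether some averaged form of the equation survives the loss of equicontinuity. Theorem \ref{thm:main} shows that none does. Any property that is stable under weak-$*$ convergence in $L^\infty$ and holds for all solutions on $Z$ holds for all continuous functions. A linear equation cannot behave in this way, since it passes to distributional limits. The statement is closer to the flexibility theorems of Nash \cite{Nash} and De Lellis--Sz\'ekelyhidi \cite{DS}. Here, however, the equation is scalar and elliptic, it obeys the comparison principle, and the solutions are analytic. Theorem \ref{thm:strong} shows that the equation is not closed under strong $L^p$ convergence either. Taking $g\in L^p$ that is not in $L^{p'}$ near the origin, it also rules out every estimate of $\|u\|_{L^{p'}(B_{1/2})}$ in terms of $\|u\|_{L^p(B_1)}$, for $1\le p<p'\le\infty$.

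We do not claim that our solutions are entire, or that the sequences in Theorem \ref{thm:strong} are uniformly bounded. We also leave open whether solutions are strongly dense in $L^p(B_1)$ in some dimension.

The main idea is to operate on the helicoid of \cite{FLW} one turn at a time. When the helicoid turns quickly, it is very convex in $z$ near each minimum in $z$. After a Legendre transform in $z$, equation \eqref{eq:SL} becomes, to leading order, the $(n-1)$-dimensional equation with phase $\Theta-\pi/2$, in which the dual variable is only a parameter. We may therefore steer the solution through any prescribed $(n-1)$-dimensional solution $v$ and back. Adding a concave function of the dual variable makes it stay near $v$ for most of the turn, at no cost in the sup norm. The same can be done at the maxima, with phase $\Theta+\pi/2$. Stacking many modified turns produces arbitrary averages of $(n-1)$-dimensional solutions of the two phases, and these averages are dense.

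Several ingredients have earlier sources. Legendre transforms are used to build examples in \cite{WY13,MS24}. The leading-order equation is the degenerate special Lagrangian equation of Rubinstein--Solomon \cite{RS}, whose partial Legendre transform was studied by Darvas--Rubinstein \cite{DR}. To pass from approximate to exact solutions we combine barriers with Savin's theorem \cite{Savin}, as in \cite[Section 3]{MS24}.

\section{Proof of Theorem \ref{thm:main}}

We first build approximate solutions out of pieces that agree with the helicoid at both ends. We then correct them to exact solutions, and finally compute their weak limits.

Fix $n\ge3$ and $|\Theta|<(n-2)\pi/2$, and set
$$
\theta=\frac{\Theta}{n-2},\qquad D=\overline{B_2'},\qquad Y=\left[-\tfrac14,\tfrac14\right].
$$
We use the letter $F$ for symmetric matrices of any size. Thus $F(M)$ is an argument of $\det(I+\ii M)$. A function $v\in C^\infty(D)$ is called a \textit{valley} if $F(D^2v)=\Theta-\pi/2$, a \textit{ridge} if $F(D^2v)=\Theta+\pi/2$, and a \textit{sheet} in either case.

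For functions $U(q,s)$ and $\phi(q,y)$, define
\begin{align*}
\mathcal E_\ep[U]&=F\begin{pmatrix}U_{qq}&\ep^{-1}U_{qs}\\ \ep^{-1}U_{qs}^T&\ep^{-2}U_{ss}\end{pmatrix}-\Theta &&(\ep>0),\\
\mathcal G_\ep[\phi]&=F\begin{pmatrix}\phi_{qq}&\ep\phi_{qy}\\ \ep\phi_{qy}^T&\ep^{2}\phi_{yy}\end{pmatrix}-\Theta+\frac\pi2 &&(\ep\ge0).
\end{align*}
Then $U(q,z/\ep)$ solves \eqref{eq:SL} exactly when $\mathcal E_\ep[U]=0$. Also, $\mathcal G_0[\phi]=0$ exactly when every $\phi(\cdot,y)$ is a valley.

If $\phi\in C^\infty(D\times Y)$ and $\phi_{yy}<0$, its partial Legendre transform $\phi^*$ is defined by
\begin{equation}\label{eq:legendre}
\phi^*(q,s)=\phi(q,y)+ys,\qquad s=-\phi_y(q,y),
\end{equation}
on the region $-\phi_y(q,-\frac14)\le s\le-\phi_y(q,\frac14)$, $q\in D$.

\begin{lemma}\label{lem:legendre}
For every $\ep>0$, we have $\mathcal E_\ep[\phi^*](q,-\phi_y(q,y))=\mathcal G_\ep[\phi](q,y)$.
\end{lemma}

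\begin{proof}
Put $A=\phi_{qq}$, $b=\ep\phi_{qy}$ and $c=\ep^2\phi_{yy}<0$. Since $\phi^*_q=\phi_q$ and $\phi^*_s=y$, the matrices appearing in $\mathcal G_\ep[\phi]$ and $\mathcal E_\ep[\phi^*]$ are
$$
M=\begin{pmatrix}A&b\\ b^T&c\end{pmatrix},\qquad
N=\begin{pmatrix}A-bb^T/c&-b/c\\ -b^T/c&-1/c\end{pmatrix}.
$$
Multiplying out, we find
$$
(I+\ii N)\begin{pmatrix}I&0\\ -b^T&-c\end{pmatrix}
=\begin{pmatrix}I&0\\ 0&\ii\end{pmatrix}(I+\ii M).
$$
Taking determinants gives $F(N)-F(M)-\pi/2\in2\pi\Z$. This quantity is continuous on the convex set of triples $(A,b,c)$ with $c<0$. It vanishes when $b=0$, because $\arctan(-1/c)=\arctan c+\pi/2$. Hence it vanishes identically.
\end{proof}

For $q\in D$, let $\tilde q=q+3e_1$, and let $(r,\vartheta)$ be the polar coordinates of $(\tilde q_1,\tilde q_2)$. Then $r\ge1$ and $|\vartheta|<\pi/4$. Define
\begin{equation}\label{eq:H}
H(q,s)=\frac{\tan\theta}{2}|\tilde q|^2+\varrho(q)\cos\bigl(s+2\vartheta(q)\bigr),
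\qquad \varrho=\frac{\sec\theta}{2}r^2\ge\frac12 .
\end{equation}
By \cite[Lemma 2.2]{FLW}, the function
$$
\frac{\tan\theta}{2}(x_1^2+x_2^2)+\frac{\sec\theta}{2}\left[(x_1^2-x_2^2)\cos 2kz-2x_1x_2\sin 2kz\right]
$$
has phase $\theta$ in $\R^3$ for $k=1$. The scaling $u\mapsto k^{-2}u(k\,\cdot)$ extends this to every real $k>0$. Each of the other $n-3$ variables in \eqref{eq:H} contributes the angle $\theta$. Therefore
\begin{equation}\label{eq:Hexact}
\mathcal E_\ep[H]=0\qquad\text{for every }\ep>0 .
\end{equation}
For $(q,y)\in D\times Y$, set
\begin{equation}\label{eq:S}
S=\pi-2\vartheta+\arcsin\frac{y}{\varrho}\in(0,2\pi),\qquad h(q,y)=H(q,S)-yS .
\end{equation}
Then $H_s(q,S)=y$, so $h_y=-S$, $h_{yy}<0$ and $h^*=H$. Lemma \ref{lem:legendre} and continuity in $\ep$ give
\begin{equation}\label{eq:hexact}
\mathcal G_\ep[h]=0\qquad\text{for every }\ep\ge0 .
\end{equation}
In particular, every $h(\cdot,y)$ is a valley.

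\begin{lemma}\label{lem:path}
For every valley $v$ there is $\psi\in C^\infty(D\times Y)$ such that $\mathcal G_0[\psi]=0$, $\psi=h$ for $|y|\ge\frac18$, and $\psi=v$ for $|y|\le\frac1{16}$.
\end{lemma}

\begin{proof}
We first show that any two valleys are joined by a smooth path of valleys. For $0\le t\le1$, let
$$
v_t(q)=t\bigl(v(0)+Dv(0)\cdot q\bigr)+\int_0^1(1-\tau)\,q^TD^2v(\tau tq)\,q\dd\tau .
$$
Then $v_1=v$, $v_0$ is a quadratic form, and $D^2v_t(q)=D^2v(tq)$. So it suffices to join two quadratic forms. Since $|\Theta-\pi/2|<(n-1)\pi/2$, for each symmetric $(n-1)\times(n-1)$ matrix $A$ there is a unique $\lambda(A)$ with $F(A+\lambda(A)I)=\Theta-\pi/2$, and $\lambda$ is smooth. Applying $A\mapsto A+\lambda(A)I$ to the line segment between the two Hessians gives the path. After reparametrization, each of these paths is constant near its endpoints, so they concatenate smoothly.

Choose a smooth $\chi:Y\to Y$ with $\chi(y)=y$ for $|y|\ge\frac18$ and $\chi(y)=0$ for $|y|\le\frac1{10}$. Let $\psi(\cdot,y)=h(\cdot,\chi(y))$ for $|y|\ge\frac1{10}$. As $|y|$ decreases from $\frac1{10}$ to $\frac1{16}$, let $\psi(\cdot,y)$ follow a path of valleys from $h(\cdot,0)$ to $v$. For $|y|\le\frac1{16}$, let $\psi=v$.
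\end{proof}

A \textit{block} of length $L$ from level $a_-$ to level $a_+$ is a function $U^\ep(q,s)$, smooth in $(\ep,q,s)\in[0,\ep_0]\times D\times[0,L]$ for some $\ep_0>0$, such that:
\begin{itemize}
\item $U^\ep=H(q,s)+a_-$ near $s=0$ and $U^\ep=H(q,s-L)+a_+$ near $s=L$, in neighborhoods independent of $\ep$;
\item $|\mathcal E_\ep[U^\ep]|\le C\ep^{50}$ for $0<\ep\le\ep_0$, with $C$ independent of $\ep$.
\end{itemize}
Two blocks placed end to end form a block whenever their levels match. Adding a constant to a block shifts both of its levels.

Let $\ell\ge1$. We say that a block \textit{follows the sheet $v$ for time $\ell$ with constant $C_0$} if
\begin{equation}\label{eq:follow}
L\le\ell+C_0,\qquad |U^0|\le C_0,\qquad |U^0-v|\le\frac{C_0}{\ell}\quad\text{on }D\times J
\end{equation}
for some interval $J\subset[0,L]$ of length $\ell$. In the next two statements it is essential that $C_0$ does not depend on $\ell$.

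\begin{lemma}\label{lem:surgery}
For every valley $v$ there is $T>0$ with the following property. Given $a_-,a_+\ge T$, there is $C_0$ such that, for every $\ell\ge1$, some block from level $a_-$ to level $a_+$ follows $v$ for time $\ell$ with constant $C_0$.
\end{lemma}

\begin{proof}
\textit{Step 1: the leading term.} Let $\psi$ be given by Lemma \ref{lem:path}. Fix nonnegative functions $\beta_0\in C_c^\infty((-\frac15,\frac15))$ and $\beta_1\in C_c^\infty((\frac18,\frac15))$ such that $\beta_0$ is even,
$$
\beta_0>\psi_{yy}\quad\text{on }D\times\left[-\tfrac18,\tfrac18\right],\qquad \int t\beta_1(t)\dd t=1 .
$$
Set $T=1+\int_0^{1/4}t\beta_0\dd t$. Given $\ell\ge1$, let $\delta=1/(16\ell^2)$, and choose an even nonnegative $\beta\in C_c^\infty((-\delta,\delta))$ with $\int\beta=\ell$. Since $\int_0^{1/4}t\beta\dd t\le1$, the numbers
$$
c_\pm=a_\pm-\int_0^{1/4}t(\beta_0+\beta)\dd t
$$
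satisfy $0\le c_\pm\le a_\pm$. Define $\gamma$ on $Y$ by $\gamma(0)=\gamma'(0)=0$ and
$$
\gamma''(y)=\beta_0(y)+\beta(y)+c_+\beta_1(y)+c_-\beta_1(-y),
$$
and put $b_\pm=\gamma'(\pm\frac14)$. Then $b_+-b_-\le\ell+C$, where in this step $C$ denotes constants independent of $\ell$. Moreover,
\begin{equation}\label{eq:moment}
0\le y\gamma'(y)-\gamma(y)=\int_0^yt\gamma''(t)\dd t\le\max(a_-,a_+),
\end{equation}
and the integral equals $a_\pm$ for $\pm y\ge\frac15$.

Let $\phi_0=\psi-\gamma$. Then $\mathcal G_0[\phi_0]=0$. We also have $(\phi_0)_{yy}<0$, by the choice of $\beta_0$ where $|y|\le\frac18$, and because $\psi=h$ elsewhere. By \eqref{eq:moment},
\begin{equation}\label{eq:ends}
\phi_0=h+a_\pm-b_\pm y\qquad\text{for }\pm y\ge\tfrac15 .
\end{equation}
At the point $s=\gamma'(y)-\psi_y(q,y)$, formula \eqref{eq:legendre} reads
$$
\phi_0^*=\psi-y\psi_y+(y\gamma'-\gamma).
$$
Hence $|\phi_0^*|\le C$. For $|y|\le\delta$ we have $\psi=v$ and $s=\gamma'(y)$, and these values of $s$ cover $[-\ell/2,\ell/2]$. Therefore
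\begin{equation}\label{eq:plateau}
0\le\phi_0^*-v\le\delta\,\gamma'(\delta)\le\frac{C}{\ell}\qquad\text{on }D\times[-\ell/2,\ell/2].
\end{equation}

\textit{Step 2: higher-order terms.} Now $\ell$ is fixed, and constants may depend on it. We construct $\phi_1,\phi_2,\ldots\in C^\infty(D\times Y)$, vanishing for $|y|\ge\frac15$, such that for each $j\ge0$
\begin{equation}\label{eq:formal}
\mathcal G_\ep\bigl[\phi_0+\ep\phi_1+\dots+\ep^j\phi_j\bigr]=O(\ep^{j+1})\qquad\text{uniformly on }D\times Y .
\end{equation}
The left side is smooth in $(\ep,q,y)$, so the case $j=0$ follows from $\mathcal G_0[\phi_0]=0$. Suppose that \eqref{eq:formal} holds with $j-1$ in place of $j$. Its left side is then $\ep^jf_j+O(\ep^{j+1})$ with $f_j\in C^\infty(D\times Y)$. By \eqref{eq:hexact} and \eqref{eq:ends}, $f_j=0$ for $|y|\ge\frac15$.

Adding $\ep^j\phi_j$ changes the left side by $\ep^j\mathcal L_y\phi_j+O(\ep^{j+1})$, where
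$$
\mathcal L_y\,\varphi=\tr\left[\bigl(I+(D_q^2\phi_0(\cdot,y))^2\bigr)^{-1}D_q^2\varphi\right].
$$
This operator acts in $q$ alone. It is uniformly elliptic on $D$, has no zeroth-order term, and its coefficients are smooth in $(q,y)$. For each $y$, let $\phi_j(\cdot,y)$ be the unique solution of
$$
\mathcal L_y\phi_j=-f_j\quad\text{in }B_2',\qquad \phi_j=0\quad\text{on }\partial B_2' .
$$
By Schauder theory \cite[Chapter 6]{GT}, $\phi_j$ is smooth on $D\times Y$. By uniqueness, it vanishes for $|y|\ge\frac15$. This proves \eqref{eq:formal}.

\textit{Step 3: the block.} Let $\phi^\ep=\sum_{j=0}^{49}\ep^j\phi_j$. For small $\ep$ we have $\phi^\ep_{yy}<0$, and $\phi^\ep$ satisfies \eqref{eq:ends}. Thus $(\phi^\ep)^*$ is smooth in $(\ep,q,s)$ on the region
$$
S(q,-\tfrac14)+b_-\le s\le S(q,\tfrac14)+b_+ ,
$$
and it equals $H(q,s-b_\pm)+a_\pm$ near the upper and lower boundary, respectively. By \eqref{eq:S}, this region lies in $b_-<s<b_++2\pi$. Extend $(\phi^\ep)^*$ by these two formulas to $D\times[b_-,b_++2\pi]$, and translate the interval to $[0,L]$, where $L=b_+-b_-+2\pi$.

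Since $H$ is $2\pi$-periodic in $s$, the resulting function $U^\ep$ has the required form near both ends. Lemma \ref{lem:legendre}, \eqref{eq:formal} and \eqref{eq:Hexact} give $\mathcal E_\ep[U^\ep]=O(\ep^{50})$. The bounds \eqref{eq:follow} were proved in Step 1.
\end{proof}

\begin{proposition}\label{prop:block}
For every sheet $v$ there is $C_0$ such that, for every $\ell\ge1$, some block from level $0$ to level $0$ follows $v$ for time $\ell$ with constant $C_0$.
\end{proposition}

\begin{proof}
Let $v$ be a valley, and let $T$ be as in Lemma \ref{lem:surgery}. Apply that lemma with $\ell=1$ and $(a_-,a_+)=(T,2T)$, and again with $(2T,T)$, and subtract $T$. This gives fixed blocks from level $0$ to level $T$, and from level $T$ to level $0$. Between them, insert the block from level $T$ to level $T$ that follows $v$ for time $\ell$.

Let $v$ be a ridge. Then $-v$ is a valley for the phase $-\Theta$. Let $V^\ep$ be the corresponding block, of length $L$. The function \eqref{eq:H} for the phase $-\Theta$ is $-H(q,s+\pi)$. Hence $-V^\ep(q,s-\pi)$ equals $H(q,s)$ near $s=\pi$, and $H(q,s-L-2\pi)$ near $s=L+\pi$. Extending it by these formulas to $[0,L+2\pi]$ gives the required block.
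\end{proof}

The next lemma corrects an approximate solution whose error is small compared with a fixed power of its derivatives. Norms of $D^2w$ and $D^3w$ are their norms as multilinear forms.

\begin{lemma}\label{lem:correct}
There is $c(n)>0$ with the following property. Let $K\ge1$ and $0<\delta\le c(n)K^{-16}$. If $w\in C^\infty(\overline{B_2})$ satisfies
$$
|D^2w|\le K,\qquad |D^3w|\le K,\qquad |F(D^2w)-\Theta|\le\delta,
$$
then there is a real-analytic solution $u$ of \eqref{eq:SL} in $B_{3/2}$ with $|u-w|\le10K^2\delta$.
\end{lemma}

\begin{proof}
By Harvey--Lawson \cite{HL09}, the Dirichlet problem for \eqref{eq:SL} on a ball has a continuous viscosity solution for every phase and all continuous boundary data. Let $u$ be the solution in $B_2$ with boundary values $w$.

Put $t=5K^2\delta$. We may assume $t\le1$. For $|\tau|\le1$, the derivative of $F(D^2w+\tau I)$ in $\tau$ is at least $n/(5K^2)$. Hence
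\begin{equation}\label{eq:strict}
F(D^2w-tI)<\Theta<F(D^2w+tI).
\end{equation}
Comparing $u$ with $w\pm\frac t2(4-|x|^2)$ gives $|u-w|\le2t$.

It remains to prove regularity. We use Savin's theorem \cite{Savin} in the following form. Let $G$ be a smooth elliptic function of symmetric matrices with $G(0)=0$. Suppose that $\frac12I\le DG\le\frac32I$ and $|D^2G|\le1$ on $\{|M|\le1\}$. Then there is $c_1=c_1(n)\in(0,1)$ such that every viscosity solution of $G(D^2\tilde u)=0$ in $B_1$ with $|\tilde u|\le c_1$ is $C^{2,\alpha}$ in $B_{1/2}$.

Fix $x_0\in B_{3/2}$. By \eqref{eq:strict}, there is $A=D^2w(x_0)+\tau I$ with $|\tau|<t$ and $F(A)=\Theta$. Let $P$ be the quadratic polynomial with Hessian $A$ that agrees with $w$ to first order at $x_0$. For $0<\rho\le\frac12$,
\begin{equation}\label{eq:flat}
|u-P|\le3t+K\rho^3\qquad\text{in }B_\rho(x_0).
\end{equation}
Let $R=(I+A^2)^{1/2}$, so that $R\ge I$ and $|R|^2\le5K^2$. For $\kappa>0$, the function
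$$
\tilde u(x)=\frac{(u-P)(x_0+\rho R^{-1}x)}{\kappa\rho^2},\qquad x\in B_1,
$$
is a viscosity solution of $G(D^2\tilde u)=0$, where
$$
G(M)=\kappa^{-1}\bigl(F(A+\kappa RMR)-\Theta\bigr).
$$
We have $DF(M)=\operatorname{Re}\,(I+\ii M)^{-1}=(I+M^2)^{-1}$ and $|(I+\ii M)^{-1}|\le1$. So $|D^2F|\le C(n)$ everywhere, and
$$
G(0)=0,\qquad DG(0)=I,\qquad |D^2G|\le C(n)\kappa K^4 .
$$
Choose $\kappa=c_2K^{-4}$, with $c_2=c_2(n)\in(0,1)$ so small that $G$ satisfies the hypotheses above. Then choose $\rho=c_1\kappa/(2K)$. By \eqref{eq:flat},
$$
|\tilde u|\le\frac{3t}{\kappa\rho^2}+\frac{K\rho}{\kappa}=\frac{60K^{16}\delta}{c_1^2c_2^3}+\frac{c_1}{2}\le c_1,
$$
provided that $c(n)$ is small. Thus $u$ is $C^{2,\alpha}$ near $x_0$. By Schauder theory and \cite{Morrey}, it is real-analytic there.
\end{proof}

We can now stack arbitrary sheets in an arbitrary order.

\begin{proposition}\label{prop:stack}
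Let $v_1,\dots,v_m$ be sheets. There is $M$, depending only on $n$, $\Theta$ and these sheets, with the following property. For every step function $\iota:[-1,1]\to\{1,\dots,m\}$ and every $\eta>0$, there are a solution $u$ on $Z$ and a set $E\subset[-1,1]$ with $|E|<\eta$ such that $|u|\le M$ on $Z$ and
\begin{equation}\label{eq:stack}
|u(q,z)-v_{\iota(z)}(q)|<\eta\qquad\text{for all }(q,z)\in Z\text{ with }z\notin E .
\end{equation}
\end{proposition}

\begin{proof}
Let $C_0$ be a common constant in Proposition \ref{prop:block} for $v_1,\dots,v_m$, and fix $\ell\ge1$ with $4C_0/\ell<\eta$. For each $i$, let $U_i^\ep$ be a block from level $0$ to level $0$ that follows $v_i$ for time $\ell$. Extend $\iota$ by constants to $\R$, and let $\nu$ be its number of jumps.

Given a small $\ep>0$, place blocks end to end, starting at $s=-2/\ep$ and stopping after passing $s=2/\ep$. The block that starts at $s_0$ is taken to be a translate of $U^\ep_{\iota(\ep s_0)}$. Call the resulting smooth function $U(q,s)$, and set $w(q,z)=U(q,z/\ep)$. Only $m$ different blocks are used. Hence, on $\overline{B_2}$,
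$$
|D^2w|+|D^3w|\le C\ep^{-3},\qquad |F(D^2w)-\Theta|\le C\ep^{50},
$$
with $C$ independent of $\ep$. Since $50>3\cdot16$, Lemma \ref{lem:correct} applies for small $\ep$. It gives a real-analytic solution $u$ in $B_{3/2}\supset Z$ with $|u-w|\le C\ep^{44}$.

Each $U_i^\ep$ tends uniformly to $U_i^0$ as $\ep\to0$. So for small $\ep$ we have $|u|\le M:=C_0+1$ on $Z$. Moreover, $|u-v_i|<\eta$ wherever $z/\ep$ lies in the interval $J$ of a block of type $i$.

Let $E$ consist of those $z\in[-1,1]$ for which $z/\ep$ lies outside the intervals $J$, or lies in a block across which $\iota$ jumps. Then \eqref{eq:stack} holds. By \eqref{eq:follow}, the complement of $J$ takes up a fraction at most $C_0/\ell$ of each block, and each block has length at most $\ep(\ell+C_0)$ in the variable $z$. Therefore, for small $\ep$,
$$
|E|\le\frac{3C_0}{\ell}+2\nu\ep(\ell+C_0)<\eta .
$$
\end{proof}

\begin{lemma}\label{lem:hull}
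Finite convex combinations of sheets are dense in $C(\overline{B_1'})$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex hull of all sheets, and let $Q=\frac{\tan\theta}{2}|q|^2$. Fix orthonormal vectors $\xi,\xi'\in\R^{n-1}$ and a number $a\ge3$. Put $t=a+\xi\cdot q$, which is at least $1$ on $D$, and $\tau=\xi'\cdot q$. For $b\in\R$, the function
$$
\omega_b=\frac{(\tau+b)^2}{2t}+\frac{t^3}{6}
$$
has a positive definite Hessian $W$ in the variables $(t,\tau)$, with $\det W=1$. Hence $\tr W\ge2$, and
$$
\det\bigl(I_2+\ii(\tan\theta\,I_2\pm\sec\theta\,W)\bigr)=\ii e^{\ii\theta}\sec^2\theta\,\bigl(2\sin\theta\pm\tr W\bigr)
$$
has argument $\theta\pm\pi/2$. Both this number and the phase of a $2\times2$ matrix lie in $(-\pi,\pi)$. So $\tan\theta\,I_2\pm\sec\theta\,W$ has phase $\theta\pm\pi/2$. The remaining $n-3$ directions contribute $\theta$ each. Thus $Q+\sec\theta\,\omega_b$ is a ridge and $Q-\sec\theta\,\omega_b$ is a valley.

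Since $\omega_b+\omega_{-b}-2\omega_0=b^2/t$, we have
\begin{align*}
Q\pm\frac{b^2\sec\theta}{4t}
={}&\frac14(Q\pm\sec\theta\,\omega_b)+\frac14(Q\pm\sec\theta\,\omega_{-b})\\
&+\frac12(Q\mp\sec\theta\,\omega_0)\in\mathcal K .
\end{align*}
As $b$ is arbitrary, $Q+c/(a+\xi\cdot q)\in\mathcal K$ for every $c\in\R$. By convexity, $Q+\mathcal V\subset\mathcal K$, where $\mathcal V$ is the linear span of the functions $1/(a+\xi\cdot q)$ with $a\ge3$ and $|\xi|=1$.

Suppose that a finite signed measure on $\overline{B_1'}$ annihilates $\mathcal V$. Expanding in powers of $1/a$, we see that it annihilates $(\xi\cdot q)^j$ for all $\xi$ and all $j\ge0$. It therefore annihilates all polynomials, and so it is zero. By the Hahn--Banach theorem, $\mathcal V$ is dense in $C(\overline{B_1'})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose points $z_j\in[-1,1]$ and a finite continuous partition of unity $\chi_j(z)$ such that $\sum_j\chi_j(z)f(q,z_j)$ is within $\eta/2$ of $f$ on $Z$. Approximate each $f(\cdot,z_j)$ within $\eta/2$ by Lemma \ref{lem:hull}. This gives sheets $v_1,\dots,v_m$ and continuous functions $\mu_i\ge0$ with $\sum_i\mu_i=1$ such that
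$$
\tilde f(q,z)=\sum_{i=1}^m\mu_i(z)v_i(q)
\qquad\text{satisfies}\qquad \|\tilde f-f\|_{L^\infty(Z)}<\eta .
$$

Divide $[-1,1]$ into $k$ equal intervals. Divide each such interval $\Lambda$ into $m$ subintervals of lengths $\int_\Lambda\mu_i\dd z$, and let $\iota_k=i$ on the $i$th one. Then $v_{\iota_k(z)}(q)-\tilde f(q,z)$ is bounded independently of $k$, and its integral in $z$ over each $\Lambda$ is zero.

Let $u_k$ be the solution given by Proposition \ref{prop:stack} for $\iota_k$, with tolerance $1/k$. Then $|u_k|\le M$, with $M$ independent of $k$, and
\begin{equation}\label{eq:vertical}
\sup_{|q|\le1}\ \sup_{-1\le a<b\le1}\left|\int_a^b(u_k-\tilde f)(q,z)\dd z\right|\le\frac Ck .
\end{equation}
Together with the uniform bound, this gives $u_k\overset{*}{\rightharpoonup}\tilde f$ in $L^\infty(Z)$.

Next, \eqref{eq:vertical} shows that for every $\eta>0$ there is a solution $u$ on $Z$ such that $|\int_a^b(u-f)\dd z|\le3\eta$ for all $q$, $a$ and $b$. Integrating by parts in $z$, we obtain
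$$
\left|\int(u-f)\varphi\dd x\right|\le3\eta\,\|\partial_z\varphi\|_{L^1}\qquad\text{for all }\varphi\in C_c^\infty(B_1).
$$
Letting $\eta\to0$ shows that $f$ is a limit of solutions in $\mathcal D'(B_1)$. Since $C(Z)$ is dense in $\mathcal D'(B_1)$, so are the solutions.

Finally, suppose that $\Theta\ge(n-2)\pi/2$, and order the eigenvalues of a solution as $\lambda_1\ge\dots\ge\lambda_n$. Then $\arctan\lambda_{n-1}+\arctan\lambda_n\ge0$, so $\lambda_{n-1}\ge|\lambda_n|$ and $\Delta u\ge0$. This inequality passes to distributional limits, so solutions are not dense. For $\Theta\le-(n-2)\pi/2$, apply the same argument to $-u$.
\end{proof}

\section{Proof of Theorem \ref{thm:strong}}

We apply Proposition \ref{prop:stack} once in each of the dimensions $d+1,\dots,n$. The solutions produced in one dimension serve as the sheets in the next.

Define $\Theta_n=\Theta$ and, for $j=n,\dots,d+1$,
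$$
\Theta_{j-1}=\begin{cases}\Theta_j-\pi/2,&\Theta_j\ge0,\\ \Theta_j+\pi/2,&\Theta_j<0.\end{cases}
$$

\begin{lemma}\label{lem:phases}
We have $|\Theta_j|<(j-2)\pi/2$ for $d+1\le j\le n$, and $|\Theta_d|\le\pi/2$.
\end{lemma}

\begin{proof}
Note that $|\Theta_{j-1}|=\bigl||\Theta_j|-\pi/2\bigr|$. If $\Theta_j$ is subcritical in dimension $j$, then $\Theta_{j-1}$ is subcritical in dimension $j-1$ when $j\ge5$, and also when $j=4$ and $\Theta_4\ne0$. The class of $\Theta_j-j\pi/2$ modulo $\pi$ does not depend on $j$. So, for $n\ge4$, we have $\Theta_4=0$ exactly when $d=3$. For $n=3$ we always have $d=2$. This proves the first claim. The second follows from $|\Theta_{d+1}|<\pi$.
\end{proof}

Set $\mu=\tan(\Theta_d/d)$ and $P=\frac\mu2(x_1^2+\dots+x_d^2)$.

\begin{proof}[Proof of Theorem \ref{thm:strong}]
We prove the following statement by induction on $j=d,\dots,n$: for every $R>0$ and every $g\in C(\R^{j-d})$, the function $P+g$ is a limit in $L^p$, on the closed ball of radius $R$ in $\R^j$, of solutions on that ball with phase $\Theta_j$. The case $j=n$ implies the theorem, because compactly supported continuous functions are dense in $L^p(\R^{n-d})$.

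For $j=d$, the function $g$ is a constant and $P+g$ is itself a solution. Let $j>d$, and assume the statement for $j-1$. The scaling $u\mapsto R^{-2}u(R\,\cdot)$ preserves both the equation and $P$, so we may take $R=1$. We use the notation of Section 2 in dimension $j$, with the phase $\Theta_j$. This phase is subcritical by Lemma \ref{lem:phases}.

Write $f=P+g$ and fix $\sigma>0$. By uniform continuity, there are points $z_1,\dots,z_m$ and a step function $\iota:[-1,1]\to\{1,\dots,m\}$ such that
$$
|f(q,z)-f(q,z_{\iota(z)})|<\sigma\qquad\text{on }Z .
$$
By the induction hypothesis with $R=2$, there are solutions $v_i$ on $D$ with phase $\Theta_{j-1}$ such that
$$
\|v_i-f(\cdot,z_i)\|_{L^p(B_2')}<\sigma .
$$
Since $\Theta_{j-1}=\Theta_j\pm\pi/2$, each $v_i$ is a sheet. The function $V(q,z)=v_{\iota(z)}(q)$ satisfies $\|V-f\|_{L^p(Z)}\le C(j)\sigma$.

Apply Proposition \ref{prop:stack} with tolerance $\eta$. The resulting solution $u$ satisfies
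$$
\int_Z|u-V|^p\dd x\le|B_1'|\Bigl(2\eta^p+\eta\bigl(M+\max_i\|v_i\|_{L^\infty(D)}\bigr)^p\Bigr).
$$
Since $M$ does not depend on $\eta$, the right side is less than $\sigma^p$ for small $\eta$. Hence $\|u-f\|_{L^p(Z)}\le(C(j)+1)\sigma$. As $\sigma$ is arbitrary and $\overline{B_1}\subset Z$, the induction is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOS} A. Bhattacharya, G. Orriols and A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.

\bibitem{DR} T. Darvas and Y. A. Rubinstein, \emph{A minimum principle for Lagrangian graphs}, Comm. Anal. Geom. \textbf{27} (2019), 857--876.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. (2) \textbf{170} (2009), 1417--1436.

\bibitem{FLW} Z. Fan, C. Li and Z. Wang, \emph{Failure of interior H\"older and gradient estimates for the subcritical special Lagrangian equation}, arXiv:2609.01531.

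\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{HL82} F. R. Harvey and H. B. Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{HL09} F. R. Harvey and H. B. Lawson, Jr., \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. \textbf{62} (2009), 396--443.

\bibitem{Joyce} D. Joyce, \emph{Constructing special Lagrangian $m$-folds in $\C^m$ by evolving quadrics}, Math. Ann. \textbf{320} (2001), 757--797.

\bibitem{LW} C. Li and W. Wei, \emph{Sharp small-height estimates for subcritical special Lagrangian equations in dimension three}, arXiv:2610.01986.

\bibitem{MS24} C. Mooney and O. Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, Duke Math. J. \textbf{173} (2024), 2929--2945.

\bibitem{MS25} C. Mooney and R. Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, arXiv:2510.17202.

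\bibitem{Morrey} C. B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{NV10} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010), 1179--1188.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

\bibitem{RS} Y. A. Rubinstein and J. P. Solomon, \emph{The degenerate special Lagrangian equation}, Adv. Math. \textbf{310} (2017), 889--939.

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{WY13} D. Wang and Y. Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. \textbf{135} (2013), 1157--1177.

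\bibitem{WY14} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. \textbf{136} (2014), 481--499.

\bibitem{WY10} M. Warren and Y. Yuan, \emph{Hessian and gradient estimates for three dimensional special Lagrangian equations with large phase}, Amer. J. Math. \textbf{132} (2010), 751--770.

\bibitem{Yuan06} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1355--1358.

\end{thebibliography}

\end{document}
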